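# Rigidity of flat and tilted Ising interfaces up to the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge4$ and $\beta>\beta_c(d)$. Jiang and Lang proved that, under Dobrushin boundary conditions, the Ising magnetization at the origin is bounded below uniformly in the volume. We prove that the magnetization profile approaches the pure-phase values exponentially fast, and that the interface has exponential tails and maximum height of order $\log N$. We also construct localized tilted interfaces at every $\beta>\beta_c$, including the interface with normal $(1,1,1,1)$ in $\mathbb Z^4$. For $d\ge5$ this gives uncountably many extremal Gibbs states. For $d=3$ we obtain logarithmic bounds at every $\beta>\beta_c$.

## 1. Results

Consider the nearest-neighbour Ising model on $\mathbb Z^d$, $d\ge3$, at inverse temperature $\beta>\beta_c(d)$. Let $\mu^\pm$ be the plus and minus states, and let $m^*=\mu^+(\sigma_0)>0$. Positive constants $c,C$ depend only on $d,\beta$ and on any parameter shown as a subscript. They may change from line to line.

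For finite $V\subset\mathbb Z^d$, let $\langle\cdot\rangle^{\rm Dob}_V$ be the zero-field measure with boundary spins $+1$ at heights $x_d\ge0$ and $-1$ at heights $x_d<0$. Put
$$\Lambda_N=([-N,N]^{d-1}\times[-N,N-1])\cap\mathbb Z^d .$$
A *Dobrushin state* is a subsequential limit of $\langle\cdot\rangle^{\rm Dob}_{\Lambda_N}$.

We locate the interface through the Edwards–Sokal coupling. Mark each edge independently with probability $p=1-e^{-2\beta}$, and call it *open* if it is marked and its endpoints have equal spins. Write $\mathbb P$ for the joint law. Let $\mathcal K_N$ be the set of sites joined to a minus boundary site by an open path through $\Lambda_N$, and let $H_N=\max\{x_d:x\in\mathcal K_N\}$.

### Previous results

Dobrushin [D] proved rigidity of the horizontal interface for $d\ge3$ and large $\beta$. Also for large $\beta$, Gheissari and Lubetzky [GL] proved a law of large numbers for its maximum. Van Beijeren [vB] proved $\inf_N\langle\sigma_0\rangle^{\rm Dob}_{\Lambda_N}>0$ for $\beta>\beta_c(d-1)$. The best result valid up to the critical point is that of Jiang and Lang [JL]:
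$$\inf_N\langle\sigma_0\rangle^{\rm Dob}_{\Lambda_N}>0\qquad\text{for all }d\ge4,\ \beta>\beta_c(d).$$
This shows that Dobrushin states are not translation invariant. It gives no tail bound, and it does not exclude that the interface escapes to infinity with positive probability.

For tilted interfaces, Adhikari, Gheissari and Peled [AGP] proved localization of integer-valued height functions that have zero slope and low temperature in two coordinates. Laslier and Lubetzky [LL] proved Gaussian free field fluctuations for tilted Ising interfaces in $d=3$ at large $\beta$. The set of extremal Ising states on $\mathbb Z^d$, $d\ge3$, has been conjectured to be at most countable; see the introduction of [V].

### New results

**Theorem 1.** Let $d\ge4$ and $\beta>\beta_c(d)$. For all $N\ge 1$ and all $x\in\Lambda_N$ with $x_d\ge0$,
$$\langle\sigma_x\rangle^{\rm Dob}_{\Lambda_N}\ge\max\{c,\ m^*-Ce^{-cx_d}\},\qquad \mathbb P(x\in\mathcal K_N)\le Ce^{-cx_d}.$$
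Moreover $\mathbb P(c\log N\le H_N\le C\log N)\to1$, and every Dobrushin state $\mu^{\rm Dob}$ satisfies
$$e^{-C(x_d+1)}\le m^*-\mu^{\rm Dob}(\sigma_x)\le Ce^{-cx_d}\qquad(x_d\ge0).$$

The corresponding statements below the interface follow by symmetry.

**Theorem 2.** Let $d\ge4$ and $\beta>\beta_c(d)$. Let $n\in\mathbb R^d$ be a unit vector such that either

- (I) at least three coordinates of $n$ vanish, in which case set $\gamma=1$; or
- (II) at least four coordinates of $n$ have the same absolute value, in which case set $\gamma=1/3$.

Then there is a zero-field Gibbs state $\nu_n$, invariant under all lattice translations orthogonal to $n$, such that
$$|\nu_n(\sigma_x)-m^*\operatorname{sign}(x\cdot n)|\le Ce^{-c|x\cdot n|^\gamma}\qquad(x\in\mathbb Z^d).$$
The constants do not depend on $n$, which may be irrational.

Every Gibbs state $\nu$ is dominated by $\mu^+$, so their marginals on a finite set $A$ are within total variation distance $\frac12\sum_{x\in A}(m^*-\nu(\sigma_x))$. Both theorems therefore give convergence to the pure phases for all local observables. To my knowledge, the direction $(1,1,1,1)$ in $\mathbb Z^4$ is new even at low temperature.

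**Corollary 3.** For $d\ge5$ and every $\beta>\beta_c(d)$, the Ising model on $\mathbb Z^d$ has continuum many extremal Gibbs states. In particular, the countability conjecture is false for $d\ge5$.

**Theorem 4.** Let $d=3$ and $\beta>\beta_c(3)$. For all large $N$ and all $x\in\Lambda_N$ with $x_3\ge0$,
$$\langle\sigma_x\rangle^{\rm Dob}_{\Lambda_N}\ge\max\Big\{\frac c{\log N},\ m^*-Ce^{-cx_3/\log N}-CN^{-6}\Big\}.$$
Moreover $\mathbb P(x\in\mathcal K_N)\le Ce^{-cx_3/\log N}+CN^{-6}$ and $\mathbb P(H_N\le C\log^2N)\to1$.

We do not treat arbitrary normals or finite-volume tilted boundary conditions. Theorem 4 does not decide whether roughening occurs in $d=3$.

### Method

We pin the interface by a weak linear field (Section 2) and show that block magnetizations concentrate (Section 3). In case (I) and for $d=3$ we use Gaussian domination, with a transverse slice as a vector spin, as in [JL]. In case (II) we replace it by a new inequality that uses only diagonal reflections. Section 4 proves estimates for arbitrary zero-field boundary conditions, and Section 5 uses them to turn concentration into a bound on the profile. Section 6 transfers this bound to finite volume by a reflection inequality, following [vB, JL].

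Write $B_r(x)=x+([-r,r]^d\cap\mathbb Z^d)$, $B_r=B_r(0)$ and $\partial B_r=B_r\setminus B_{r-1}$. Let $\bar\sigma_B$ be the average spin in $B$. We use the FKG inequality and the standard monotonicity properties of Ising and random-cluster measures freely.

## 2. A weak linear field

Fix $\varepsilon\in(0,1/3)$. After applying a lattice symmetry, we are in one of three cases.

| Case | Normal | $D$ | $\alpha_i$, $1\le i\le D$ | $\gamma$ | $\ell$ |
|---|---|---|---|---|---|
| (I) | $n_1=n_2=n_3=0$ | 3 | $e_i$ | $1$ | $1$ |
| (II) | $n_1=n_2=n_3=n_4$ | 3 | $e_i-e_4$ | $1/3$ | $1$ |
| (III) | $d=3$, $n=e_3$ | 2 | $e_i$ | $1$ | $\log(1/\varepsilon)$ |

In each case $\alpha_i\cdot n=0$.

For $t\in\mathbb R$, let $\mu_t$ be the maximal Gibbs state for the weight
$$\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y+\varepsilon\sum_x(x\cdot n+t)\sigma_x\Big).$$
It is the limit of the measures with plus boundary conditions. It is tail trivial, and it is invariant under every lattice automorphism preserving $x\cdot n$. Set $M(t)=\mu_t(\sigma_0)$. Then $M$ is nondecreasing and
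$$\mu_t(\sigma_x)=M(t+x\cdot n).$$

**Lemma 5.** For almost every $t$ the Gibbs state is unique. Moreover,
$$M(t)\ge0\quad(t\ge0),\qquad M(-t)\le-M(s)\quad(s<t).\tag{1}$$

*Proof.* By the symmetry $\sigma_x\mapsto-\sigma_{-x}$, the minimal state at $t$ has magnetization $-M(-t-x\cdot n)$ at $x$. The maximal and minimal magnetizations at $x$ thus differ by $\Delta(t+x\cdot n)$, where $\Delta(t)=M(t)+M(-t)\ge0$.

Let $Z^\pm(t)$ be the partition functions in $B_L$ with $\pm$ boundary conditions. Then
$$\frac{d}{dt}\log\frac{Z^+}{Z^-}\ge\varepsilon\sum_{x\in B_L}\Delta(t+x\cdot n),\qquad\Big|\log\frac{Z^+}{Z^-}\Big|\le CL^{d-1}.$$
Integrating gives $\varepsilon|B_L|\int_{\mathbb R}\Delta\le CL^{d-1}$. Hence $\Delta=0$ almost everywhere, which gives uniqueness.

For $t\ge0$ we have $2M(t)\ge\Delta(t)\ge0$. For $s<t$, choose $u\in(s,t)$ with $\Delta(u)=0$. Then $M(-t)\le M(-u)=-M(u)\le-M(s)$. ∎

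Since $\int_{\mathbb R}M'\le2$, we can fix $t_0\in(0,1)$ such that the Gibbs state at $t_0$ is unique, all the derivatives $M'(t_0+z)$, $z\in\mathbb Z$, exist, and
$$\sum_{z\in\mathbb Z}M'(t_0+z)\le2.\tag{2}$$
Write $\mu=\mu_{t_0}$.

## 3. Concentration of block magnetizations

For finitely supported $g:\mathbb Z^d\to\mathbb R$, put
$$\nabla_\alpha g=\sum_xg(x)(\sigma_{x+\alpha}-\sigma_x),\qquad |g|^2=\sum_xg(x)^2 .$$
Thus $\nabla_\alpha g$ is a random variable. We write $\|\cdot\|_q$ for the norm in $L^q(\mu)$.

Gaussian domination [FSS, Theorem 2.1] concerns vector spins $S_x$ on an even torus, with weight $\exp(\beta\sum_{x\sim y}S_x\cdot S_y)$ and an arbitrary compactly supported single-site measure. It states that
$$\mathbb E\exp\sum_{x,i}g_i(x)\cdot(S_{x+e_i}-S_x)\le\exp\Big(\frac1{2\beta}\sum_{x,i}|g_i(x)|^2\Big).$$
In cases (I) and (III) the field does not depend on the first $D$ coordinates. Apply the inequality on $(\mathbb Z/2L\mathbb Z)^D\times\{-L,\dots,L\}^{d-D}$, with each transverse slice as one spin. By uniqueness, these measures converge to $\mu$ as $L\to\infty$. Therefore
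$$\mu\Big(\exp\sum_{i\le D}\nabla_{e_i}g_i\Big)\le\exp\Big(\frac1{2\beta}\sum_{i\le D}|g_i|^2\Big).\tag{3}$$

The next lemma supplies a substitute in case (II). Its proof uses the forward–backward martingale decomposition of Lyons and Zheng [LZ], in a discrete form similar to [NPSS]. For other uses of diagonal reflections, see [MM, AD].

**Lemma 6.** In cases (I) and (II), let $g$ be supported on one coset of $\mathbb Z\alpha_1+\mathbb Z\alpha_2+\mathbb Z\alpha_3$. Then for $q\ge2$ and $i\le 3$,
$$\|\nabla_{\alpha_i}g\|_q^2\le Cq^{1/\gamma}|g|^2.$$

*Proof.* Case (I) follows from (3). In case (II), we have $\alpha_i\cdot\alpha_i=2$ and $\alpha_i\cdot\alpha_k=1$ for $i\ne k$. Fix $\alpha\in\{\alpha_1,\alpha_2,\alpha_3\}$ and define the layers $L_j=\{x:x\cdot\alpha=j\}$. Along an edge, $x\cdot\alpha$ changes by at most one. Let $\mathcal F_j,\mathcal F_{\le j},\mathcal F_{\ge j}$ be generated by the spins in the indicated layers.

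*Step 1: the layers form a Markov chain.* This is the global Markov property of the maximal state [F]; we recall the proof. Let $f$ be an increasing local function of the spins in $U=\{x:x\cdot\alpha>j\}$. Let $f_R(\sigma)$ be its expectation in $B_R\cap U$, with boundary condition $\sigma$ on $L_j$ and plus elsewhere.

Then $f_R$ is increasing and $\mathcal F_j$-measurable, and $f_R\ge\mu(f\mid\mathcal F_{\le j})$. If $\mu^+_{B_R}$ is the plus measure in $B_R$ with the same field, then
$$\mu(f_R)\le\mu^+_{B_R}(f_R)=\mu^+_{B_R}(f)\longrightarrow\mu(f).$$
So $f_R\to\mu(f\mid\mathcal F_{\le j})$ in $L^1$, and this conditional expectation is $\mathcal F_j$-measurable. The same holds with the two sides exchanged.

*Step 2: two martingales.* Put $g_j=g\mathbf 1_{L_j}$ and
$$F_j=\sum_xg_j(x)\sigma_x,\qquad F_j'=\sum_xg_j(x)\sigma_{x+\alpha}.$$
The reflection $x\mapsto x+(j+1-x\cdot\alpha)\alpha$ is a lattice automorphism preserving $\mu$. It fixes $L_{j+1}$ pointwise and exchanges $F_j$ and $F_j'$. Hence
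$$G_j:=\mu(F_j\mid\mathcal F_{j+1})=\mu(F_j'\mid\mathcal F_{j+1}),$$
and
$$\nabla_\alpha g=\sum_j(F_j'-G_j)-\sum_j(F_j-G_j).$$
By Step 1, the terms of the first sum are martingale differences for the filtration $(\mathcal F_{\le j+2})_j$. Those of the second are martingale differences for $(\mathcal F_{\ge j})_j$, with $j$ decreasing.

Martingale differences satisfy $\|\sum\xi_j\|_q^2\le(q-1)\sum\|\xi_j\|_q^2$ for $q\ge2$ [R]. Also, $F_j-G_j$ and $F_j'-G_j$ have the same law. Finally, $\|F_j-G_j\|_q\le2\|F_j-Z_j\|_q$ for every $\mathcal F_{j+1}$-measurable $Z_j$. Therefore
$$\|\nabla_\alpha g\|_q^2\le16q\sum_j\|F_j-Z_j\|_q^2.\tag{4}$$

*Step 3: iteration.* If $\alpha'\cdot\alpha=1$, we may take $Z_j=\sum_xg_j(x)\sigma_{x+\alpha'}$. This gives
$$\|\nabla_\alpha g\|_q^2\le16q\sum_j\|\nabla_{\alpha'}g_j\|_q^2.$$
Apply this with $(\alpha,\alpha')=(\alpha_1,\alpha_2)$, and then to each resulting term with $(\alpha_2,\alpha_3)$. Finally apply (4) with $\alpha=\alpha_3$ and $Z_j=0$.

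The function $g$ has now been split according to the three values $x\cdot\alpha_1,x\cdot\alpha_2,x\cdot\alpha_3$. These values determine $x$ within a coset, because the Gram matrix of the $\alpha_i$ is invertible. Thus $\|\nabla_{\alpha_1}g\|_q^2\le(16q)^3|g|^2$. The other indices are symmetric. ∎

**Proposition 7.** In all three cases, for every $\delta>0$ and every box $B=B_R(x)$,
$$\mu\big(|\bar\sigma_B-\mu(\bar\sigma_B)|>\delta\big)\le C_\delta\big(e^{-c_\delta(R/\ell)^\gamma}+\varepsilon\big).$$

*Proof.* We may assume that $R$ is large in terms of $\delta$. Let
$$P_r=\Big\{\sum_{i\le D}k_i\alpha_i:0\le k_i<r\Big\},\qquad A_r(y)=r^{-D}\sum_{v\in P_r}\sigma_{y+v}.$$
We have $A_r(y+r\alpha_i)-A_r(y)=\nabla_{\alpha_i}g$ with $g=r^{-D}\sum_{0\le k<r}\mathbf 1_{y+k\alpha_i+P_r}$. Since $A_{2r}(y)$ is an average of $2^D$ translates of $A_r(y)$, it follows that
$$A_{2r}(y)-A_r(y)=\sum_{i\le D}\nabla_{\alpha_i}g_{i,r},\qquad 0\le g_{i,r}\le r^{1-D}\mathbf 1_{y+P_{2r}}.\tag{5}$$

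*Cases (I) and (II).* Here $|g_{i,r}|^2\le8/r$. Tail triviality and invariance under the $\alpha_i$ give $A_r(y)\to\mu(\sigma_y)$ in every $L^q$. Summing (5) over the scales $r,2r,4r,\dots$ and using Lemma 6, we get
$$\|A_r(y)-\mu(\sigma_y)\|_q^2\le Cq^{1/\gamma}/r.$$
Put $\tilde\sigma=|B|^{-1}\sum_{y\in B}A_r(y)$ with $r=\lfloor c\delta R\rfloor$. For $c$ small, $|\tilde\sigma-\bar\sigma_B|\le\delta/4$ deterministically. By Markov's inequality, the probability in question is at most $(C_\delta q^{1/\gamma}/R)^{q/2}$. Take $q=(R/(eC_\delta))^\gamma$.

*Case (III).* For finite $V$ and $s>0$, the measure obtained by tilting $\mu$ by $\exp(\varepsilon s\sum_{w\in V}\sigma_w)$ is dominated by $\mu_{t_0+s}$. Differentiating at $s=0$ and using (2) gives
$$\varepsilon\sum_{w\in V}\operatorname{Cov}_\mu(\sigma_y,\sigma_w)\le2.$$
Let $L$ be the least power of two with $L\ge1/\varepsilon$. Then $\operatorname{Var}_\mu A_L(y)\le2\varepsilon$. Hence $\tilde\sigma=|B|^{-1}\sum_{y\in B}A_L(y)$ has mean $\mu(\bar\sigma_B)$ and variance at most $2\varepsilon$.

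Summing (5) over dyadic $r<L$ writes $A_L(y)-\sigma_y$ as $\sum_i\nabla_{e_i}g_i^y$. Here $g_i^y$ is supported in $y+P_L$ and $0\le g_i^y(y+v)\le C/(1+|v|)$, so $|g_i^y|^2\le C\ell$.

Now average over $y\in B$. The $2R+1$ horizontal planes contribute functions with disjoint supports. Thus $\tilde\sigma-\bar\sigma_B=\sum_i\nabla_{e_i}g_i$ with $|g_i|^2\le C\ell/R$. Apply (3) to $\tilde\sigma-\bar\sigma_B$, and Chebyshev's inequality to $\tilde\sigma$. ∎

## 4. Zero-field measures with arbitrary boundary conditions

Call a measure *Gibbs in $B_R$* if, given the spins outside $B_{R-1}$, it is the zero-field Ising measure in $B_{R-1}$. The estimates in this section are uniform over all such measures.

Let $E_r$ be the set of edges with both endpoints in $B_r$. Let $\phi^\xi_{B_r}$ be the FK-Ising measure on $E_r$ with boundary condition $\xi$, where $\xi=1$ means wired. Clusters in a box use only edges of that box. We use three known facts. Each holds for $d\ge3$ and $\beta>\beta_c$, uniformly in the FK boundary condition.

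- **(F1)** With probability tending to one as $r\to\infty$, a cube of side $r$ contains a cluster touching all its faces, and this is its only cluster of diameter at least $r/100$.
- **(F2)** For $\delta>0$ and large $r$, with $\phi^\xi_{B_r}$-probability at least $1-e^{-c_\delta r^{d-1}}$, some cluster meets $\partial B_r$ and has at least $(m^*-\delta)|B_r|$ vertices.
- **(F3)** $|\phi^\xi_{B_{2r}}(0\leftrightarrow\partial B_r)-m^*|\le Ce^{-cr}$.

(F1) and (F2) are Pisztora's estimates [P]; see also [W, Theorem 2.1 and Proposition 2.2]. They hold for all $\beta>\beta_c$ by Bodineau's theorems [B1, B2].

(F3) follows from two statements in [DGR] about the infinite-volume FK measure $\phi$: ratio weak mixing (Corollary 1.4 there), and the bound $\phi(0\leftrightarrow\partial B_r,\ 0\not\leftrightarrow\infty)\le e^{-cr}$.

Take a measure that is Gibbs in $B_R$. Let $\mathcal C_R$ be the set of sites joined in $B_R$ to a minus site of $\partial B_R$. Given the spins on $\partial B_R$, the open edges have law $\phi^1_{B_R}$, conditioned on the decreasing event that no two opposite boundary spins are joined. Clusters that avoid $\partial B_R$ have independent fair signs.

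For $r\le R$, condition also on which edges of $E_R\setminus E_r$ are open. Let $A\subset\mathcal C_R\cap\partial B_r$ consist of the sites of $\partial B_r$ that these edges join to a minus site of $\partial B_R$. The law on $E_r$ is then some $\phi^\xi_{B_r}$, conditioned on an event that holds whenever all edges of $E_r$ at $A$ are closed. That event has probability at least $(1-p)^{2d|A|}$, and there is no conditioning if $A=\emptyset$. So for every event $F$ determined by the open edges of $E_r$,
$$\mathbb P\big(F,\ |\mathcal C_R\cap\partial B_r|\le a\big)\le e^{4d\beta a}\max_\xi\phi^\xi_{B_r}(F),\tag{6}$$
$$\mathbb P(F)\ge\mathbb P(\mathcal C_R\cap B_r=\emptyset)\,\min_\xi\phi^\xi_{B_r}(F).\tag{7}$$

**Lemma 8.** For $\delta>0$,
$$\mathbb P\big(\bar\sigma_{B_R}+2|\mathcal C_R|/|B_R|>m^*+\delta\big)\le C_\delta e^{-c_\delta R}.$$

*Proof.* Choose $k$ with $\phi^1_{B_k}(0\leftrightarrow\partial B_k)\le m^*+\delta/3$. For $x\in B_{R-k}$, put $Y_x=1$ if $x\leftrightarrow\partial B_k(x)$, and $Y_x=\sigma_x$ otherwise. Then
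$$\sigma_x+2\cdot\mathbf 1_{x\in\mathcal C_R}\le Y_x.$$
Given the spins on $\partial B_k(x)$, the mean of $Y_x$ is the conditional probability that $x\leftrightarrow\partial B_k(x)$. By FKG this is at most $m^*+\delta/3$.

For $x$ in one residue class modulo $2k+1$, the $Y_x$ are independent given the spins outside the boxes $B_{k-1}(x)$. Apply Hoeffding's inequality to each class. The sites of $B_R\setminus B_{R-k}$ change the average by $O(k/R)$. ∎

**Lemma 9.** For $\delta\in(0,m^*)$ there are $K,r_0$ with the following property. If $r\ge r_0$ and the measure is Gibbs in $B_{4Kr}$, then with probability at least $1/2$, one of the boxes $B=B_r(3ry)$, $y\in B_K$, has $|\bar\sigma_B|\ge m^*-\delta$.

*Proof.* The boxes are disjoint. Use (F2) with $\delta/3$, the FK domain Markov property, and (6) on the whole box $B_{4Kr}$. The probability that no box contains a cluster as in (F2) is at most
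$$\exp\big(C(Kr)^{d-1}-c_\delta K^dr^{d-1}\big).$$
Fix $K$ so large that this tends to zero as $r\to\infty$.

Apply Lemma 8, with $\delta/3$, to each box and to both $\sigma$ and $-\sigma$. The exceptional events have total probability tending to zero. Outside them, a minus cluster as in (F2) forces $\bar\sigma_B\le-m^*+\delta$, and a plus cluster forces $\bar\sigma_B\ge m^*-\delta$. ∎

The next lemma says that a boundary cluster reaching the middle of a box occupies a positive fraction of it. It is modelled on the density estimates of Caffarelli and Córdoba [CC] and the minimal-section argument in [BIV].

**Lemma 10.** There is $\delta_0\in(0,m^*)$ such that
$$\mathbb P\big(\mathcal C_R\cap B_{R/4}\ne\emptyset,\ |\mathcal C_R|<\delta_0|B_R|\big)\le Ce^{-cR}.$$

*Proof.* Tile $\mathbb Z^d$ by the blocks $Q_u=ku+\{0,\dots,k-1\}^d$. Call $u$ *good* if every cluster in $B_{3k}(ku)$ that meets both $Q_u$ and $\partial B_{3k}(ku)$ also meets all $2d$ blocks adjacent to $Q_u$. Otherwise call $u$ *bad*.

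Put $\rho=e^{-1}2^{-3^d}$. By (F1), applied to $B_{3k}(ku)$ and to the adjacent blocks, we can fix $k$ so that $u$ is bad with probability at most $\rho^{7^d}$ under every FK boundary condition on $B_{3k}(ku)$. We may assume that $R$ is large in terms of $k$.

*Step 1: a Peierls bound.* Fix an integer $r\in[R/2,R]$. Call $u$ *deep* if $B_{3k}(ku)\subset B_r$, and *shallow* otherwise. Every block meeting $B_{r-4k}$ is deep. Let $S=CR^{d-1}$ be an integer that bounds both $|B_r\setminus B_{r-4k}|$ and the number of shallow blocks meeting $B_r$.

For $1\le a\le S$ and $v\ge1$, let $F(r,a,v)$ be the event that some union $X$ of clusters in $B_r$, each meeting $\partial B_r$, satisfies
$$X\cap B_{R/4}\ne\emptyset,\qquad|X|=v,\qquad|X\setminus B_{r-4k}|=a.$$
Given such an $X$, consider the nearest-neighbour components $Y$ of $\{u:Q_u\cap X\ne\emptyset\}$. Let $\partial Y$ be the set of sites of $Y$ adjacent to the infinite component of $\mathbb Z^d\setminus Y$. This set is $*$-connected, that is, connected for $\ell^\infty$-adjacency [DP, Lemma 2.1], [T]. The set $\Gamma=\bigcup_Y\partial Y$ has three properties.

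1. It has at most $a$ shallow sites, and all its deep sites are bad. Indeed, all neighbours of a good deep site of $Y$ belong to $Y$.
2. Each of its $*$-components contains a shallow site. Indeed, each $Y$ contains a shallow site $u$. Take the outward ray from $u$ along a coordinate with $|ku_i|>r-3k$. The last site of $Y$ on this ray is shallow and lies in $\partial Y$.
3. $|\Gamma|\ge s_0:=c_1(v^{1-1/d}+R)$. Indeed, $Y$ and $\partial Y$ have the same projections onto the coordinate hyperplanes, so $|\partial Y|\ge|Y|^{1-1/d}$ by the Loomis–Whitney inequality. Also $\sum_Y|Y|\ge v/k^d$, and one $Y$ has a projection of size at least $R/(4k)-1$.

We now count sets $\Gamma$ of size $s$. There are at most $(eS/a)^a$ choices for the shallow sites. Exploring from them, there are at most $2^{3^ds}$ choices for $\Gamma$. Some residue class modulo $7$ contains at least $(s-a)/7^d$ deep sites of $\Gamma$, and their boxes $B_{3k}(ku)$ are disjoint. So all deep sites are bad with probability at most $\rho^{s-a}$.

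Summing over $s\ge s_0$ gives, for a constant $C_1\ge e$,
$$e^{4d\beta a}\max_\xi\phi^\xi_{B_r}(F(r,a,v))\le2(C_1S/a)^a\exp\big(-c_1(v^{1-1/d}+R)\big).\tag{8}$$

*Step 2: growth of the volume.* Put $V_r=|\mathcal C_R\cap B_r|$ and $a_r=V_r-V_{r-4k}$. If $\mathcal C_R$ meets $B_{R/4}$, then $X=\mathcal C_R\cap B_r$ witnesses $F(r,a_r,V_r)$, and $1\le|\mathcal C_R\cap\partial B_r|\le a_r$.

Apply (6) and (8), and sum over the polynomially many triples $(r,a,v)$ with $a\log(C_1S/a)\le c_1v^{1-1/d}$. Outside an event of probability $Ce^{-cR}$, if $\mathcal C_R$ meets $B_{R/4}$, then
$$a_r\log(C_1S/a_r)>c_1V_r^{1-1/d}\qquad\text{for all }r\in[R/2,R].$$
Put $v_r=V_r/R^d$ and $\zeta=(2d-2)/(2d-1)<1$. Using $\log y\le2d\,y^{1/(2d)}$, the last display gives
$$R(v_r-v_{r-4k})\ge c\,v_r^\zeta .$$
By concavity, $v_r^{1-\zeta}-v_{r-4k}^{1-\zeta}\ge c/R$. Summing over $r=R,R-4k,\dots$ in $[R/2,R]$ yields $v_R\ge c$. ∎

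**Proposition 11.** If $\nu$ is Gibbs in $B_{8r}$, then
$$\nu(\sigma_0)\ge m^*-Ce^{-cr}-2\sum_{R\in\{r,8r\}}\nu\big(\bar\sigma_{B_R}<m^*-\delta_0\big).$$

*Proof.* Let $\pi_R=\mathbb P(\mathcal C_R\cap B_{R/4}\ne\emptyset)$. Lemma 10, together with Lemma 8 for $\delta=\delta_0/2$, gives
$$\pi_R\le\nu(\bar\sigma_{B_R}<m^*-\delta_0)+Ce^{-cR}.$$
Clusters avoiding $\partial B_r$ have fair signs, so
$$\nu(\sigma_0)=\mathbb P(0\leftrightarrow\partial B_r)-2\,\mathbb P(0\in\mathcal C_r).$$
By (7) for the boxes $B_{2r}\subset B_{8r}$ and by (F3), this is at least $m^*-Ce^{-cr}-\pi_{8r}-2\pi_r$. ∎

## 5. The profile and the tilted states

**Proposition 12.** In all three cases, for every $\varepsilon\in(0,1/3)$ and $t\ge0$,
$$M(t)\ge m^*-Ce^{-c(t/\ell)^\gamma}-C\varepsilon t^{d+1}.$$

*Proof.* By enlarging $C$, we may assume that $t\ge C_2\ell$ and $\varepsilon t^{d+1}\le1/C_2$, for a large constant $C_2$.

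Obtain $\tilde\mu$ from $\mu$ by resampling the spins in $B_{2t}$ at zero field. The total absolute field in that box is at most $C\varepsilon t^{d+1}$, so
$$\|\mu-\tilde\mu\|_{\rm TV}\le C\varepsilon t^{d+1}.\tag{9}$$
The results of Section 4 apply to $\tilde\mu$ in every box contained in $B_{2t}$.

*Step 1: the profile comes close to $m^*$.* Take $\delta=\delta_0/4$, and let $K,r_0$ be given by Lemma 9. Choose $r=\lceil C_3\ell\rceil\ge r_0$, with $C_3$ so large that the constants of Proposition 7 satisfy
$$(2K+1)^dC_\delta e^{-c_\delta(r/\ell)^\gamma}\le1/8.$$
Put $w=20dKr$. For $C_2$ large we have $t\ge4w$.

Let $x$ be a lattice point nearest to $(w/2)n$. Every $y\in B_{4Kr}(x)$ has $0\le y\cdot n+t_0\le w$. By Lemma 9, (9) and Proposition 7, with positive $\mu$-probability some box $B\subset B_{4Kr}(x)$ satisfies both
$$|\bar\sigma_B|\ge m^*-\delta\qquad\text{and}\qquad|\bar\sigma_B-\mu(\bar\sigma_B)|\le\delta.$$
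By (1), $0\le\mu(\bar\sigma_B)\le M(w)$. Hence $M(w)\ge m^*-\delta_0/2$.

*Step 2: the tail.* Now let $x$ be a lattice point nearest to $(t/2)n$, and let $r=\lfloor t/(40d)\rfloor$. Every $y\in B_{8r}(x)$ has $y\cdot n\ge t/4\ge w$. By Step 1, $\mu(\bar\sigma_B)\ge m^*-\delta_0/2$ for $B=B_r(x)$ and for $B=B_{8r}(x)$. For both boxes, Proposition 7 gives
$$\mu(\bar\sigma_B<m^*-\delta_0)\le Ce^{-c(t/\ell)^\gamma}+C\varepsilon.$$
Apply Proposition 11 to $\tilde\mu$ around $x$, and use (9). This gives the claimed lower bound for $\mu(\sigma_x)$. Finally, $\mu(\sigma_x)=M(x\cdot n+t_0)\le M(t)$. ∎

**Proof of Theorem 2.** Let $\nu_n$ be a subsequential limit of $\mu_0$ as $\varepsilon\downarrow0$. The fields tend to zero locally, so $\nu_n$ is a zero-field Gibbs state. It inherits the stated translation invariance.

Recall that $\mu_0(\sigma_x)=M(x\cdot n)$. Proposition 12 bounds this from below when $x\cdot n\ge0$. Together with $M(-t)\le-M(t-1)$, it bounds it from above when $x\cdot n\le-1$. Since $|\nu_n(\sigma_x)|\le m^*$, letting $\varepsilon\downarrow0$ proves the estimate. The range $|x\cdot n|\le1$ is absorbed into $C$. ∎

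**Proof of Corollary 3.** Every Gibbs state $\pi$ has $|\pi(\sigma_x)|\le m^*$. For $v\in\mathbb Z^d$ with $v\cdot n\neq0$, Theorem 2 gives
$$\sum_{k\ge1}\big(m^*-\operatorname{sign}(v\cdot n)\,\nu_n(\sigma_{kv})\big)<\infty.$$
By Tonelli's theorem, almost every extremal component $\pi$ of $\nu_n$ satisfies
$$\pi(\sigma_{kv})\longrightarrow m^*\operatorname{sign}(v\cdot n)\qquad\text{for all such }v.$$
Choose one such component $\pi_n$. If $n\ne n'$, some $v\in\mathbb Z^d$ has $v\cdot n>0>v\cdot n'$, so $\pi_n\ne\pi_{n'}$. For $d\ge5$, condition (I) holds on a whole circle of unit vectors. ∎

## 6. Dobrushin boundary conditions

Take $n=e_d$. This is case (I) if $d\ge4$, and case (III) if $d=3$. Let $\bar x$ be the reflection of $x$ in the plane $x_d=-\frac12$. The following comparison is of the type used in [vB, MM, JL]. We prove it with the duplicated variables of Ellis and Monroe [EM].

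**Lemma 13.** Let $V\subset B_{3N}$ be invariant under $x\mapsto\bar x$. Let $x\in V$ have height $z=x_d\ge0$. Then for all $t\ge0$,
$$2\langle\sigma_x\rangle^{\rm Dob}_V\ge M(t+z+\tfrac12)-M(t-z-\tfrac12)-C\varepsilon N^{d+1}.$$

*Proof.* Take $L>3N+2$. For $u\in\Lambda_L$ with $u_d\ge0$, put
$$S_u=\tfrac12(\sigma_u+\sigma_{\bar u}),\qquad T_u=\tfrac12(\sigma_u-\sigma_{\bar u}).$$
An Ising model on $\Lambda_L$ with fields $h_u$ has weight proportional to
$$\exp\Big(2\beta\sum_{u\sim v}(S_uS_v+T_uT_v)+2\beta\sum_{u_d=0}S_u^2+\sum_u(a_uS_u+b_uT_u)\Big),$$
where $a_u=h_u+h_{\bar u}$ and $b_u=h_u-h_{\bar u}$. Suppose $a,b\ge0$. Take an independent, primed system with $a'=0$ and $b'\ge b$. We claim that
$$\langle T_x\rangle'\ge\langle T_x\rangle.\tag{10}$$

At each site set
$$(w_1,w_2,w_3,w_4)=(S+S',\ S-S',\ T+T',\ T'-T).$$
The exponent of the product weight is a polynomial in these variables with nonnegative coefficients.

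Consider the single-site sum of a monomial $w_1^iw_2^jw_3^kw_4^l$. We may flip the signs of $S$ and $S'$, flip the signs of $T$ and $T'$, or exchange the two copies. These symmetries show that the sum vanishes unless $i,j,k,l$ have the same parity. In that case it is nonnegative, because $S^2+T^2=1$ gives
$$w_1w_2w_3w_4=(S^2-S'^2)^2.$$
Expanding the exponential shows that $w_4$ has nonnegative mean at $x$. This proves (10).

For the first system, take the field $\varepsilon(u_d+\frac12+t)$ and plus boundary conditions, absorbed into $h$. Then $a_u\ge0$ and $b_u=\varepsilon(2u_d+1)\ge0$. As $L\to\infty$,
$$2\langle T_x\rangle\to M(t+z+\tfrac12)-M(t-z-\tfrac12).$$

For the second system, take $b'=b$ on $V$ and let $b'\to\infty$ off $V$. This gives the Dobrushin measure on $V$, with an antisymmetric field of total absolute value at most $C\varepsilon N^{d+1}$. By symmetry $\langle T_x\rangle'=\langle\sigma_x\rangle'$. Removing the field changes this value by at most $C\varepsilon N^{d+1}$. ∎

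**Proof of Theorems 1 and 4.** For $d\ge4$, let $\varepsilon\downarrow0$ at fixed $N$. For $d=3$, take $\varepsilon=N^{-10}$ with $N$ large. Write
$$\psi_N(z)=\begin{cases}Ce^{-cz},&d\ge4,\\ Ce^{-cz/\log N}+CN^{-6},&d=3.\end{cases}$$

*Magnetization.* Use Lemma 13 with $t=0$. By (1), $M(z+\frac12)-M(-z-\frac12)\ge2M(z)$. So Proposition 12 gives
$$\langle\sigma_x\rangle^{\rm Dob}_V\ge m^*-\psi_N(x_d)\tag{11}$$
for every symmetric $V\subset B_{3N}$ and every $x\in V$ with $x_d\ge0$.

Next, Proposition 12 provides an integer $w\le C\ell$ with $M(w)\ge m^*/2$, once $\varepsilon$ is small. The difference in Lemma 13 is at least $M(t+\frac12)-M(t-\frac12)$. Average over $t=0,\dots,w$ and use $M(-\frac12)\le0$. This gives
$$\langle\sigma_x\rangle^{\rm Dob}_{\Lambda_N}\ge\frac{m^*}{4(w+1)}-C\varepsilon N^{d+1}.$$
We obtain the lower bound $c$ for $d\ge4$, and $c/\log N$ for $d=3$.

*Tail of the interface.* Let $x\in\Lambda_N$ have height $z\ge30$; smaller heights are absorbed into $C$. Put $j=\lfloor2z/3\rfloor$. Let $W$ be the set of minus boundary sites of $\Lambda_N$, and let $W'$ be its reflection in the plane at height $j-\frac12$. Set
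$$V=(\Lambda_{3N}+je_d)\setminus(W\cup W').$$
This set is symmetric about that plane. It contains $\Lambda_N$. It also contains $B_{z/4}(x)$, because $W'$ lies at heights at least $2j>5z/4$.

Let $\mathbb P'$ be the coupling on $V$ with boundary spins plus at heights $\ge j$ and minus below. All spins of $W$ are minus under $\mathbb P'$. Hence its spin marginal on $\Lambda_N$ is dominated by $\langle\cdot\rangle^{\rm Dob}_{\Lambda_N}$. For fixed marks, the event that $x$ is joined to $W$ through $\Lambda_N$ is decreasing in the spins. Therefore
$$2\,\mathbb P(x\in\mathcal K_N)\le2\,\mathbb P'(x\leftrightarrow V^c,\ \sigma_x=-1)=\mathbb P'(x\leftrightarrow V^c)-\mathbb E'\sigma_x.$$
By FKG and (F3), applied inside $B_{z/4}(x)$, the first term on the right is at most $m^*+Ce^{-cz}$. By (11), $\mathbb E'\sigma_x\ge m^*-\psi_N(z-j)$, and $z-j\ge z/3$. After adjusting constants,
$$\mathbb P(x\in\mathcal K_N)\le\psi_N(z).$$
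If $H_N\ge z$, then $\mathcal K_N$ contains a site of height exactly $z$. So $\mathbb P(H_N\ge z)\le(2N+1)^{d-1}\psi_N(z)$, which gives both upper bounds on $H_N$.

*Lower bound on $H_N$.* Choose $N$ disjoint paths. Each starts at a side boundary site of height $-1$, takes one step into $\Lambda_N$, and then rises vertically to height $z$. Given all other spins and marks, each path is entirely minus and marked with probability at least $e^{-C(z+1)}$. Thus
$$\mathbb P(H_N<z)\le(1-e^{-C(z+1)})^N.$$
This tends to zero for $z=\lceil c\log N\rceil$ with $c$ small.

*Dobrushin states.* Let $d\ge4$. The upper bound on $m^*-\mu^{\rm Dob}(\sigma_x)$ follows from (11). For the lower bound, let $y$ be the site of height $-1$ below $x$. By symmetry,
$$\mathbb P(y\in\mathcal K_N)\ge-\langle\sigma_y\rangle^{\rm Dob}_{\Lambda_N}\ge c.$$
The segment from $y$ to $x$ is minus and marked with probability at least $e^{-C(x_d+1)}$. Both events are decreasing in the spins and increasing in the marks. So FKG gives $\mathbb P(x\in\mathcal K_N)\ge e^{-C(x_d+1)}$. Finally,
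$$\langle\sigma_x\rangle^{\rm Dob}_{\Lambda_N}=\mathbb P(x\leftrightarrow\Lambda_N^c)-2\,\mathbb P(x\in\mathcal K_N)\le\langle\sigma_x\rangle^+_{\Lambda_N}-e^{-C(x_d+1)}.$$
Letting $N\to\infty$ completes the proof. ∎
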